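\documentclass[reqno,11pt]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\RR}{\mathbf R}
\newcommand{\Cone}{\mathbf C}
\newcommand{\Fam}{\mathscr F}
\newcommand{\Haus}{\mathcal H}
\newcommand{\normal}{\mathbf n}
\newcommand{\Two}{\mathrm{I\!I}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand*\dif{\mathop{}\!\mathrm d}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Div}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
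\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Minimal laminations and the singular set of a $1$-harmonic function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that in every dimension $d$, the level sets of a function of locally least gradient form a Lipschitz minimal lamination outside a closed $(d-8)$-rectifiable set whose $\rho$-neighborhood locally has volume $O(\rho^8)$.
This proves a conjecture of Backus, with the optimal bound.
The main estimate extends the theorem of Naber and Valtorta from one area-minimizing hypersurface to an arbitrary nested family of them.
We also prove the converse for Lipschitz laminations, with no hypothesis on curvature.
\end{abstract}

\maketitle

\section{Introduction}
Backus \cite[Theorem B]{Bac} proved that on a Riemannian manifold of dimension $d\le7$, the level sets of a function of locally least gradient form a Lipschitz minimal lamination.
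He also proved a converse for laminations of bounded curvature.
If $d\ge8$ the level sets can be singular, and he conjectured that the theorem survives outside a set of codimension $8$ \cite[\S1.3]{Bac}.
A function may have uncountably many level sets, so the regularity theory for one hypersurface does not control the union of their singular sets.

We show that this union is rectifiable and obeys the same sharp volume bound as the singular set of a single minimizer.

\subsection{Minimal laminations}
Let $M$ be a smooth Riemannian manifold without boundary, of dimension $d\ge2$.
We follow \cite{Bac}, except that a lamination may be empty.

\begin{definition}
A \emph{Lipschitz lamination} is a closed set, its \emph{support}, covered by bi-Lipschitz charts $F:I\times J\to M$ called \emph{flow boxes}.
Here $I$ is an interval and $J\subset\RR^{d-1}$ is a box or a ball.
In a flow box the support is $F(K\times J)$ for a closed set $K\subseteq I$, and each \emph{plaque} $N_k:=F(\{k\}\times J)$, $k\in K$, is a $C^1$ hypersurface.
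Transition maps preserve germs of plaques, so the plaques fit together into \emph{leaves}.
The lamination is \emph{minimal} if the leaves have zero mean curvature.
\end{definition}

\begin{definition}
An \emph{orientation} is a unit normal $\normal$ to the leaves which points towards increasing $k$ in a covering family of flow boxes.
A \emph{transverse measure} gives each flow box a Radon measure $\mu$ with support $K$, compatibly with the transition maps.
The \emph{Ruelle--Sullivan current} of these data is given in each flow box by
$\int_K\normal^\flat\,\Haus^{d-1}|_{N_k}\dif\mu(k)$.
\end{definition}

\subsection{Level sets of \texorpdfstring{$1$}{1}-harmonic functions}
A function $u\in BV_\loc(M)$ has \emph{least gradient} if no compactly supported perturbation lowers its total variation.
It has \emph{locally least gradient}, or is \emph{$1$-harmonic}, if this holds in a neighborhood of each point.
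Its \emph{level sets} are the sets $\partial\{u>t\}$ and $\partial\{u<t\}$, $t\in\RR$.
Let $\Sigma_u$ be their union, and $S_u$ the union of their singular sets.

\begin{mainthm}\label{thmA}
Let $d\ge2$ and $u\in BV_\loc(M)$.
\begin{enumerate}
\item Suppose that $u$ has locally least gradient. Then:
\begin{enumerate}
\item $S_u$ is closed, and is empty if $d\le7$. If $d\ge8$, it is countably $(d-8)$-rectifiable, and for each $U\Subset M$,
$$\vol\{p\in U:\dist(p,S_u)<\rho\}=O(\rho^8)\qquad\text{as }\rho\to0.$$
\item $\Sigma_u\setminus S_u$ is the support of a Lipschitz minimal lamination $\lambda$ of $M\setminus S_u$. Its leaves are the components of the sets $N\setminus S_u$, where $N$ is a level set.
\item $\lambda$ has an orientation and a transverse measure whose Ruelle--Sullivan current is $\dif u$.
\item If $u$ has least gradient, then each leaf is an open subset of an area-minimizing boundary.
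\end{enumerate}
\item Conversely, if $\dif u$ is the Ruelle--Sullivan current of a measured oriented Lipschitz minimal lamination of $M$, then $u$ has locally least gradient and $S_u=\emptyset$.
\end{enumerate}
\end{mainthm}

The exponent $8$ is attained by $u=1_{\Omega\times\RR^{d-8}}$, where $\partial\Omega$ is the Simons cone \cite{BDG}.
Part (2) shows that $S_u$ is the smallest closed set outside which (1b) and (1c) can hold.
A lamination of bounded curvature is Lipschitz \cite[Theorem A]{Bac}, so (2) contains \cite[Theorem B(2a)]{Bac}, and for $d\le7$ the two parts are now exact converses.\footnote{The global converse \cite[Theorem B(2b)]{Bac} needs whole level sets to be minimizing, and not just their components, as the indicator function of a slab shows. In that form it follows from the coarea formula in every dimension.}
For foliations, the automatic regularity in (2) goes back to Solomon \cite{Sol}.
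We do not know whether (2) holds when the flow boxes are merely continuous.

\subsection{Nested families of minimizers}
A \emph{minimizer} is a set whose indicator function has least gradient.
A \emph{chain} is a family $\Fam$ of minimizers which is totally ordered by inclusion.
Let $Z_\rho$ be the set of points at which some $\partial E$, $E\in\Fam$, is singular or has $|\Two|\ge1/\rho$.
Let $S^j$ be the set of points $x$ such that, for some $E\in\Fam$, we have $x\in\partial E$ and no tangent cone of $E$ at $x$ is invariant under a $(j+1)$-dimensional space of translations.
Thus $S^{d-8}$ is the union of the singular sets.

\begin{mainthm}\label{thmB}
For $d\ge8$ there are $\Lambda,C>0$, depending only on $d$, with the following property.
Let $g$ be a smooth metric on $B_4\subset\RR^d$ with $\|g-g_{\rm euc}\|_{C^4}\le\Lambda$, and let $\Fam$ be a chain in $(B_4,g)$. Then:
\begin{enumerate}
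\item For $0<\rho\le1$, the set $Z_\rho\cap B_1$ can be covered by $C\rho^{8-d}$ balls of radius $\rho$.
\item For $0\le j\le d-8$, the set $S^j\cap B_1$ is countably $j$-rectifiable (countable, if $j=0$).
\end{enumerate}
\end{mainthm}

After rescaling, each point of $M$ has a neighborhood of this form.
Theorem \ref{thmB} gives the following quantitative form of Theorem \ref{thmA}, whose constant does not depend on $u$.

\begin{corollary}\label{cor}
Let $u$ have least gradient in $(B_4,g)$ as above.
Let $r_u(p)$ be the supremum of those $r\le1/2$ such that every level set is smooth in $B(p,r)$, with $|\Two|<1/r$.
Then
$$\Haus^{d-8}(S_u\cap B_1)\le C,\qquad\vol\{p\in B_{1/2}:r_u(p)<\rho\}\le C\rho^8,$$
where $C=C(d)$.
If $p\in B_{1/2}\cap\Sigma_u\setminus S_u$, then $B(p,r_u(p)/C)$ lies in a $C$-bi-Lipschitz flow box in which $\normal$ has Lipschitz constant at most $C/r_u(p)$.
\end{corollary}

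So the local Lipschitz constant of $\normal$ lies in weak $L^8$.
An area-minimizing integral $(d-1)$-current without boundary in $B_4$ is a sum of boundaries of members of a chain \cite[\S27]{Sim83}, so Theorem \ref{thmB} also bounds its singular set independently of its mass.

For a single minimizer, Theorem \ref{thmB} is due to Naber and Valtorta \cite{NV}, after earlier work of Simon \cite{Sim95} on rectifiability.
For families, the closest results are the following.
\begin{enumerate}
\item Chodosh, Mantoulidis, and Schulze \cite[Theorem 1.5]{CMS24} proved that $S^j$ has Hausdorff dimension at most $j$ for disjoint minimizers in $\RR^d$. See \cite{CMSW} for Riemannian manifolds. This is the main ingredient one needs for Backus's conjecture if ``codimension'' is read as Hausdorff codimension.
\item Li \cite[Theorem 1.2]{Li} bounded the Minkowski content of the quantitative strata of such families in $\RR^d$, with a loss of $\varepsilon$ in the exponent. For the singular set this gives $O(\rho^{8-\varepsilon})$.
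\end{enumerate}
Neither result gives rectifiability, or even $\sigma$-finiteness of $\Haus^{d-8}$ on the singular set.

We use the scheme of \cite{NV}, which needs two new inputs when nearby singular points lie on different hypersurfaces.
The first is Proposition \ref{twopoint}, whose proof shows that the separation of two nested minimizers is bounded \emph{linearly} by their failure to be cones.
The second is a Liouville theorem.
Recall that a nonflat minimizing cone $\Omega\subset\RR^8$ is foliated by the dilates of a smooth minimizing hypersurface $H$ \cite{HS}.

\begin{mainthm}\label{thmC}
Let $\Omega\subset\RR^8$ be any nonflat minimizing cone, and $m\ge0$.
If $E$ is a minimizer in $\RR^{8+m}$ and $\emptyset\ne E\subsetneq\Omega\times\RR^m$, then $\partial E=tH\times\RR^m$ for some $t>0$.
\end{mainthm}

The case $m=0$ is in \cite{HS}.
Edelen and Sz\'ekelyhidi \cite{ES}, extending Simon \cite{Sim21}, proved such a theorem for regular cones of any dimension which are strictly stable and strictly minimizing.
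We assume neither property.
A classification of minimizing cones in $\RR^8$ has been announced by Halavati, Lihn, and Spolaor (as reported in \cite{SSF}); together with \cite{ES} it would also give Theorem \ref{thmC}, but we do not use it.
We have no analogue of Theorem \ref{thmC} for cones with singular links, and for this reason we prove no uniform volume bound for the lower strata.

\subsection{Notation and conventions}
Sets are identified up to null sets, and $\partial E:=\supp\dif1_E$.
We write $\reg$ for the regular part of a boundary, and $\normal$ for its inward unit normal.
An \emph{entire} minimizer is a minimizer in euclidean space with nonempty boundary.
A \emph{cone} is an entire minimizer which is invariant under dilations about some point, called a \emph{vertex}.
In coordinates, $B(x,r)$ and $B_r:=B(0,r)$ are open euclidean balls.
Constants $c,C>0$ may change from line to line.

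\subsection{Outline of the paper}
\begin{itemize}
\item In \S\ref{chains}, we set up blow-ups and the monotonicity formula for chains.
\item In \S\ref{liouville}, we prove Theorem \ref{thmC}. This section does not use \S\ref{chains}.
\item In \S\ref{size}, we prove Theorem \ref{thmB}, using \S\ref{chains} and \S\ref{liouville}.
\item In \S\ref{application}, we prove Theorem \ref{thmA} and Corollary \ref{cor}.
\item In Appendix \ref{gmt}, we state the known results (M1)--(M6) which are used throughout.
\end{itemize}

\section{Chains of minimizers}\label{chains}
Let $g$ and $\Fam$ be as in Theorem \ref{thmB}, but allow any $d\ge2$.
The $L^1$ closure of a chain is a chain, so we may assume that $\Fam$ is closed.
Then $\Sigma:=\bigcup_{E\in\Fam}\partial E$ is closed by (M1).

Suppose that $x\in\partial E\cap\partial E'$ with $E,E'\in\Fam$.
Tangent cones of $E$ and $E'$ at $x$ along the same scales are nested, hence equal by (M2).
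So $x$ is regular for both sets or for neither.
If it is regular, then $E=E'$ near $x$ by Hopf's maximum principle.
Thus $\normal(x)$ and $\kappa(x):=|\Two|(x)$ do not depend on $E$.
We set $\kappa:=\infty$ at singular points, so that $Z_\rho=\{\kappa\ge1/\rho\}$.
By (M1), $\kappa$ is upper semicontinuous on $\Sigma$.

For $x\in\Sigma$, let $E_x$ be the smallest member of $\Fam$ whose boundary contains $x$, and put $N_x:=\partial E_x$.
The function $x\mapsto\vol(E_x)$ is lower semicontinuous, and volume embeds the compact set $\Fam$ in $\RR$.
So $x\mapsto E_x$ is Borel.

\subsection{Blow-ups}
Given data $(g_i,\Fam_i)$, points $x_i\in B_1$, and scales $r_i\to0$, a \emph{blow-up} is a subsequential limit under the maps $z\mapsto(z-x_i)/r_i$.
The rescaled metrics converge in $C^4_\loc$ to a constant metric, which we regard as euclidean.
Members of $\Fam_i$ converge to minimizers in $\RR^d$, and any two such limits are nested.

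\begin{lemma}\label{nested}
Let $E,E'$ be nested cones with vertices $0,y$, and suppose that $E$ is not flat.
Then $E=E'$, and $E$ is invariant under $\RR y$.
\end{lemma}
\begin{proof}
This is contained in \cite[Proposition 3.3]{CMS23}; here is a short proof.
Taking complements if necessary, assume that $E\subseteq E'$.
Shrinking both sets about $0$ gives $E\subseteq E'-y$, so $E=E'-y$ by (M2).
Hence $E\subseteq E+y$, and by scaling $E\subseteq E+ty$ for all $t>0$.
So $-y\cdot\normal$ is a nonnegative Jacobi field which is constant along rays.
It is not positive by (M3), so it vanishes identically.
\end{proof}

\subsection{Monotonicity}
For $x\in\Sigma\cap B_1$, let $\varrho$ be the $g$-distance from $x$, and define
$$\theta(x,r):=r^{1-d}\Haus^{d-1}_g(N_x\cap\{\varrho<r\})+r,\qquad W(x,r):=\theta(x,8r)-\theta(x,r),$$
for $r\le1$ and $r\le1/8$ respectively.
These functions are Borel, and $0<\theta\le\Theta_0(d)$ by (M1).
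The vector field $Y:=\varrho\nabla\varrho$ satisfies $|\nabla Y-\mathrm{id}|\le C\Lambda\varrho$.
So if $\Lambda$ is small, the usual proof of the monotonicity formula gives
\begin{equation}\label{mono}
\theta(x,r')-\theta(x,r)\ge\int_{N_x\cap\{r<\varrho<r'\}}\frac{\normal^\flat(Y)^2}{\varrho^{d+1}}\dif\Haus^{d-1}_g+\frac{r'-r}2\qquad(0<r<r'\le1).
\end{equation}
In particular $W(x,r)\ge r$.
In coordinates $Y(z)=z-x+O(|z-x|^2)$, and therefore
\begin{equation}\label{annulus}
\int_{N_x\cap\{2r<|z-x|<7r\}}\normal^\flat(z-x)^2\dif\Haus^{d-1}(z)\le Cr^{d+1}W(x,r).
\end{equation}
Since $\theta$ is nondecreasing in $r$, we also have
\begin{equation}\label{dini}
\int_a^bW(x,t)\frac{\dif t}t\le(\log8)\big(\theta(x,8b)-\theta(x,a)\big).
\end{equation}

\begin{lemma}\label{pinched}
Fix $0<a<b$.
Suppose that $|y_i-x_i|\le r_i$ and $\theta(y_i,br_i)-\theta(y_i,ar_i)\to0$.
Then $r_i\to0$, and in a blow-up at $(x_i,r_i)$ the limit of $E_{y_i}$ is a cone with vertex the limit $y$ of $y_i$.
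\end{lemma}
\begin{proof}
By (\ref{mono}), $r_i\to0$, and $(z-y)\cdot\normal$ vanishes on the regular part of the limit in an annulus.
The regular part is connected, analytic, and unbounded by (M2), so this function vanishes identically.
\end{proof}

\section{Minimizers on one side of a cylinder}\label{liouville}
In this section we prove Theorem \ref{thmC}, and constants depend on $\Omega$ and $m$.
Write $z=(x,y)\in\RR^8\times\RR^m$, $\Cone_0:=\partial\Omega$, $\Cone:=\Cone_0\times\RR^m$, and $N:=\partial E$.

Let $H$ be as in (M4), and define $T:\Omega\to(0,\infty)$ by $x\in T(x)H$.
Then $T$ is smooth and $1$-homogeneous, $T\le|x|$, and $T$ extends continuously by $0$ to $\Cone_0$.
On $\Omega\times\RR^m$, set
$$v:=\log T,\qquad\nu_0:=\frac{\nabla v}{|\nabla v|},\qquad\phi:=\frac1{|\nabla v|}=x\cdot\nu_0.$$
We call the level sets $tH\times\RR^m$ of $v$ \emph{sheets}.
They are minimal, and $\phi$ is a positive Jacobi field on each of them.
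By (M2), $N$ does not meet $\Cone$, so $v$ is continuous on the closed set $N$.
We must show that it is constant there.

Let $\nabla^\top,\Delta^\top$ be the gradient and Laplacian along the sheets, and let
$$\mathcal L:=\Delta^\top+2\nabla^\top\log\phi\cdot\nabla^\top.$$

\subsection{Estimates on the foliation}
\begin{lemma}\label{foliation}
On $\Omega$, the sheets satisfy $|\Two|\le C/|x|$, and
$$c\dist(x,\Cone_0)\le\phi\le|x|,\qquad|\nabla^\top\phi|\le C\phi/|x|,\qquad|\nabla\phi|\le C.$$
Moreover, there is a smooth function $G$ on $\Omega$ with $\mathcal LG\ge1$ and $|\nabla^iG|\le C|x|^{2-i}$ for $i=0,1,2$.
\end{lemma}
\begin{proof}
We first show that every positive Jacobi field $J$ on $\Cone_0\setminus\{0\}$ satisfies
\begin{equation}\label{rates}
-3\le r\partial_r\log J\le-2.
\end{equation}
Let $\mu_1<\mu_2\le\cdots$ be the eigenvalues of $-\Delta-|\Two|^2$ on the link of $\Cone_0$, which is connected and $6$-dimensional.
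Let $J_i(r)$ be the corresponding coefficients of $J$.
Then $J_i$ solves an Euler equation with exponents $-\frac52\pm\sqrt{\frac{25}4+\mu_i}$.
Since $J>0$, we have $|J_i|\le C_iJ_1$ for all $r$.
Letting $r\to0$ and $r\to\infty$ gives $J_i=0$ for $i\ge2$.
Since $J_1>0$ on $(0,\infty)$, it is a nonnegative combination of the two powers, with no logarithmic term if they coincide.
By (M4), $-\frac{25}4\le\mu_1\le-6$, so both exponents lie in $[-3,-2]$.
This proves (\ref{rates}).

By homogeneity it suffices to prove the estimates on $H$ for large $|x|$.
There $H$ is the normal graph of a function $h=\dist(\cdot,\Cone_0)$, and $H/R\to\Cone_0$ smoothly away from $0$ as $R\to\infty$.
This gives the bound on $\Two$.
By Harnack's inequality and Schauder estimates, normalizations of $h(R\,\cdot)$ and $\phi(R\,\cdot)$ subconverge smoothly to positive Jacobi fields on $\Cone_0\setminus\{0\}$.
Hence $|\nabla^\top\phi|\le C\phi/|x|$, and (\ref{rates}) gives, as $|x|\to\infty$,
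$$\phi=(1+o(1))(h-r\partial_rh)\ge h,\qquad\mathcal L|x|^2=14+4x\cdot\nabla^\top\log\phi\ge2-o(1).$$
Euler's identity $\phi=\phi\,\partial_{\nu_0}\phi+x\cdot\nabla^\top\phi$ now gives $|\nabla\phi|\le C$.

Choose $R$ such that $\mathcal L|x|^2\ge1$ on $H\setminus B_R$.
Solve the Dirichlet problem for $\mathcal LG_1=1$ on a bounded smooth domain in $H$ containing $H\cap B_{5R}$.
For large $A\ge1$, the function $G_2:=A(|x|^2-9R^2)$ is below $G_1-1$ on $H\cap B_{2R}$, and above $G_1+1$ near $H\cap\partial B_{4R}$.
Take a regularized maximum of $G_1$ and $G_2$ in $B_{4R}$, extend it by $G_2$, and add $9AR^2$.
The resulting function $G$ on $H$ has $\mathcal LG\ge1$, and equals $A|x|^2$ outside a compact set.
Its $2$-homogeneous extension to $\Omega$ has the required properties.
\end{proof}

Let $z$ be a regular point of $N$, and write the unit normal there as $(\cos\alpha)\nu_0+\xi$ with $\xi\perp\nu_0$.
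Then $|\nabla_Nv|=|\xi|/\phi$.
Since the sheets are minimal, $\Delta v=\nabla^2v(\nu_0,\nu_0)$.
Differentiating $\nabla v=\nu_0/\phi$ gives
$$\nabla^2v(e,\nu_0)=-\phi^{-2}\partial_e\phi\quad\text{for all }e,\qquad\nabla^2v(\xi,\xi)=\phi^{-1}\Two(\xi,\xi),$$
where $\Two$ is the second fundamental form of the sheet.
Since $N$ is minimal, $\Delta_Nv$ is the trace of $\nabla^2v$ on $T_zN$.
So Lemma \ref{foliation} gives
\begin{equation}\label{laplace}
\Delta_Nv=2(\cos\alpha)\,\nabla^\top\log\phi\cdot\frac\xi\phi+O\Big(\frac{|\xi|^2}{\phi^2}\Big).
\end{equation}

\subsection{A barrier}
The next lemma says that the values of $v$ near the axis are controlled by its values farther out.
Barriers built from the foliation also play a central role in \cite{ES}.

\begin{lemma}\label{barrier}
There are $L\ge2$ and $\varepsilon_0,C_1>0$ with the following property.
Let $z_0=(x_0,y_0)\in N$, $s>|x_0|$, $\sigma\in\{\pm1\}$, and $0<\varepsilon\le\varepsilon_0$.
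Then there is $z_1=(x_1,y_1)\in N$, with $|x_1|\le s$ and $|y_1-y_0|\le Ls$, such that either
\begin{enumerate}
\item[(i)] $|x_1|=s$ and $\sigma v(z_1)\ge\sigma v(z_0)-C_1\varepsilon$, or
\item[(ii)] $\sigma v(z_1)\ge\sigma v(z_0)+\varepsilon$.
\end{enumerate}
\end{lemma}
\begin{proof}
By scaling, let $s=1$.
Put $Q:=\{|x|\le1,\ |y-y_0|\le L\}$ and
$$f:=G(x)-\frac{|y-y_0|^2}{4m+4},$$
so that $\mathcal Lf\ge\frac12$.
Choose $L$ so that $f\le f(z_0)-1$ at the points of $Q$ with $|y-y_0|=L$.
Let $z_1$ maximize $\sigma v+\varepsilon f$ on $N\cap Q$.
If $z_1\in\partial Q$, then (i) or (ii) holds.

Suppose that $z_1$ is an interior point.
Since $\phi\le1$ and $|\nabla f|\le C$ there, the gradient of $\sigma v+\varepsilon f$ is nonzero if $\varepsilon_0$ is small.
So $N$ lies on one side of a smooth hypersurface through $z_1$.
By (M1), $z_1$ is a regular point, and the normal to $N$ is proportional to $\nu_0+\sigma\varepsilon\phi\nabla f$.
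Hence
$$\cos\alpha=1+O(\varepsilon^2\phi^2),\qquad\xi/\phi=\sigma\varepsilon\nabla^\top f+O(\varepsilon^2\phi),\qquad\Delta_Nf=\Delta^\top f+O(\varepsilon).$$
We have $\phi|\nabla^\top\log\phi|\le C$, so (\ref{laplace}) gives
$$\Delta_N(\sigma v+\varepsilon f)=\varepsilon\mathcal Lf+O(\varepsilon^2)>0$$
at $z_1$, if $\varepsilon_0$ is small.
This is impossible at a maximum.
\end{proof}

\subsection{Proof of Theorem \ref{thmC}}
For $\ell\ge2$, let $A_\ell(s,y_0):=\{s/\ell\le|x|\le\ell s,\ |y-y_0|\le\ell s\}$.

\begin{lemma}\label{graphical}
For each $\ell\ge2$ there are $\delta_\ell\in(0,\frac12)$ and $C_\ell$ such that, for all $s>0$ and $y_0$:
\begin{enumerate}
\item The oscillation of $v$ on $N\cap A_\ell(s,y_0)$ is at most $C_\ell$.
\item Suppose that $N$ has a point $(x,y_0)$ with $|x|\le\delta_\ell s$.
Then $N$ has a point $(x',y_0)$ with $|x'|=s$.
Moreover, if $w=\pm v+\mathrm{const}$ is nonnegative on $N$, then $\sup w\le C_\ell\inf w$ on $N\cap A_\ell(s,y_0)$.
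\end{enumerate}
\end{lemma}
\begin{proof}
Let $s=1$ and $y_0=0$.
If $T>\delta_\ell$ on $N\cap A_\ell$, then (1) holds because $T\le\ell$ there.
So in both parts we may assume that $T\le\delta_\ell$ at some point of $N\cap\{|x|,|y|\le\ell\}$.
By (M1) and (M2), such sets $E$ converge to $\Omega\times\RR^m$ as $\delta_\ell\to0$.
Thus if $\delta_\ell$ is small, $N\cap A_{2\ell}$ lies in the normal graph of a small positive function over the connected set $\Cone\cap A_{3\ell}$.
This gives the point $(x',0)$.

For $z\in N\cap A_{2\ell}$, the sheet through $z$ is also such a graph.
The two height functions are positive solutions of linear elliptic equations with bounded coefficients, and have the same value $\dist(z,\Cone)$ at the foot of $z$.
So their gradients there are $O(\dist(z,\Cone))$, and $|\xi|\le C\phi$ by Lemma \ref{foliation}.
Therefore $|\nabla_Nv|\le C$, which proves (1).
By (\ref{laplace}), $|\Delta_Nv|\le C|\nabla_Nv|$, so Harnack's inequality applies to $w$.
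\end{proof}

Translate so that $N$ meets $\{y=0\}$.
For each large $R$, Lemma \ref{graphical} gives a point $p_R\in N$ with $|x|=R$ and $y=0$.
Starting from any point of $N$, it also lets us multiply $|x|$ repeatedly by $1/\delta_2$, keeping $y$ fixed and changing $v$ by a bounded amount at each step.
Hence there is $C_*$ such that
\begin{equation}\label{log}
|v(z)-v(p_R)|\le C_*\Big(1+\log\frac{2R}{|x|}\Big)\qquad\text{for }z\in N\text{ with }|x|,|y|\le2R.
\end{equation}

\subsubsection{Boundedness}
We iterate as in the proof of the Carleson estimate \cite{CFMS}.
Let
$$M_i:=M_0+i\varepsilon_0,\qquad s_i:=2Re^{-M_i/(4C_*)}.$$
Choose $M_0$, independent of $R$, so large that $L\sum_is_i\le R$ and $C_*+M_i/4<M_i-C_1\varepsilon_0$ for all $i$.
By (\ref{log}),
\begin{equation}\label{top}
|v(z)-v(p_R)|<M_i-C_1\varepsilon_0\qquad\text{for }z\in N\text{ with }s_i\le|x|\le2R,\ |y|\le2R.
\end{equation}
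Suppose that $\sigma(v(z_0)-v(p_R))\ge M_0$ for some sign $\sigma$ and some $z_0\in N$ with $|x_0|,|y_0|\le R$.
We construct $z_i\in N$ with
$$\sigma(v(z_i)-v(p_R))\ge M_i,\qquad|x_i|\le R,\qquad|y_i|\le R+L(s_0+\dots+s_{i-1}).$$
Given $z_i$, (\ref{top}) forces $|x_i|<s_i$.
Apply Lemma \ref{barrier} with $s=s_i$ and $\varepsilon=\varepsilon_0$.
Alternative (i) contradicts (\ref{top}), so (ii) provides $z_{i+1}$.

The sequence $(z_i)$ is bounded and $|v(z_i)|\to\infty$, which contradicts the continuity of $v$ on $N$.
So $|v-v(p_R)|\le M_0$ on $N\cap\{|x|,|y|\le R\}$.
Letting $R\to\infty$, we get $\omega:=\osc_Nv\le2M_0$.

\subsubsection{Constancy}
Suppose that $\omega>0$.
The functions $w_\sigma:=\sup_N(\sigma v)-\sigma v$, $\sigma=\pm1$, are nonnegative on $N$, have infimum $0$, and sum to $\omega$.
Choose $\sigma$ such that $w_\sigma(p_s)\ge\omega/2$ for a sequence $s\to\infty$.
Let $z_0\in N$.
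For large $s$ in this sequence, Lemma \ref{graphical}(2) gives $w_\sigma\ge c\omega$ on $N\cap A_L(s,y_0)$, with $c$ independent of $z_0$.
Apply Lemma \ref{barrier} with $\varepsilon:=\min(\varepsilon_0,c\omega/(2C_1))$.
In case (i) we get $w_\sigma(z_0)\ge c\omega/2$, and in case (ii) we get $w_\sigma(z_0)\ge\varepsilon$.
Thus $\inf_Nw_\sigma>0$, a contradiction.

So $N$ lies in one sheet, and equals it by the constancy theorem. \qed

\section{The size of the singular set}\label{size}
We return to the setting of \S\ref{chains}, with $d\ge8$, and put $m:=d-8$.
All centers $x,y$ below belong to $\Sigma\cap B_1$.

\subsection{Comparing different leaves}
\begin{definition}
A point $x$ is \emph{$(j,\Gamma)$-controlled at scale $r\in(0,\frac18]$} if there is an affine $j$-plane $L\ni x$ such that
$$\dist(y,L)^2\le\Gamma r^2\big(W(x,r)+W(y,r)\big)\qquad\text{whenever }|y-x|\le r.$$
\end{definition}

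Note that $W(x,r)$ and $W(y,r)$ are in general computed on different hypersurfaces.

\begin{proposition}\label{twopoint}
\leavevmode
\begin{enumerate}
\item There is $\Gamma=\Gamma(d)$ such that each $x\in Z_r$ is $(m,\Gamma)$-controlled at scale $r$.
\item If $x\in S^j$ with $j\le m$, then there is $\Gamma$, depending on $x$, such that $x$ is $(j,\Gamma)$-controlled at every scale.
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose that $x_i$ is not $(j,i)$-controlled at scale $r_i$.
In case (1), $j=m$, $x_i\in Z_{r_i}$, and $(g,\Fam)$ may depend on $i$.
In case (2), $x_i=x$ and the data are fixed.
Since $\dist(y,L)\le r_i$, we have $W(x_i,r_i)<1/i$.
Blow up at $(x_i,r_i)$, and use the rescaled coordinates from now on.
By Lemma \ref{pinched}, $N_i:=N_{x_i}$ converges to the boundary $\Cone$ of a cone with vertex $0$.

In case (1), $\Cone$ is not flat, since smooth convergence would give $r_i\kappa(x_i)\to0$.
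In case (2), $\Cone$ is a tangent cone at $x$.
So in both cases $\Cone$ is not flat, and the space $V$ of translations preserving it has dimension at most $j$.

\emph{Step 1: the plane.}
Choose linear coordinates $(w,t)\in\RR^{d-1}\times\RR$ and a closed disk $D$ such that a piece of $\reg\Cone\cap\{3<|z|<6\}$ is the graph of a function $f$ over $D$.
The corresponding piece of $N_i$ is the graph of $f_i\to f$.
Consider the quadratic forms
$$Q_i(e):=\int_D(e_t-e_w\cdot\nabla f_i)^2\dif w,\qquad e=(e_w,e_t)\in\RR^d.$$
They converge to a form whose kernel is $V$, because $\reg\Cone$ is connected and analytic.
Let $L_i$ be spanned by eigenvectors for the $j$ smallest eigenvalues of $Q_i$.
Then for large $i$,
\begin{equation}\label{eigen}
\dist(e,L_i)^2\le CQ_i(e)\qquad\text{for all }e.
\end{equation}
By assumption there is a point with rescaled position $y_i=(w_i,t_i)$, $|y_i|\le1$, such that
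\begin{equation}\label{violation}
\dist(y_i,L_i)^2>i\varepsilon_i^2,\qquad\text{where }\varepsilon_i^2:=W(x_i,r_i)+W(y_i,r_i).
\end{equation}
Here $W$ is evaluated in the original coordinates.
In particular $\varepsilon_i\to0$.
Along a subsequence $y_i\to y$, and by Lemmas \ref{pinched} and \ref{nested}, $N_i':=N_{y_i}$ also converges to $\Cone$, and $y\in V$.

\emph{Step 2: two identities.}
Write $N_i'$ over $D$ as the graph of $f_i+\ell_i$, and define
\begin{align*}
a_i&:=f_i-w\cdot\nabla f_i,\\
b_i&:=f_i+\ell_i-t_i-(w-w_i)\cdot\nabla(f_i+\ell_i),\\
\psi_i&:=t_i-w_i\cdot\nabla f_i.
\end{align*}
Up to bounded nonvanishing factors, $a_i$ is $\normal^\flat(z)$ on $N_i$, and $b_i$ is $\normal^\flat(z-y_i)$ on $N_i'$.
So (\ref{annulus}) gives $\|a_i\|_{L^2(D)}+\|b_i\|_{L^2(D)}\le C\varepsilon_i$.
Direct computation gives
\begin{equation}\label{identities}
\psi_i=a_i-b_i+\ell_i-(w-w_i)\cdot\nabla\ell_i,\qquad w\cdot\nabla\psi_i=w_i\cdot\nabla a_i.
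\end{equation}

Over any connected precompact subset of $\reg\Cone$, the hypersurfaces $N_i,N_i'$ are eventually normal graphs.
The difference of their heights has one sign, because $E_{x_i}$ and $E_{y_i}$ are nested.
It solves a linear elliptic equation which converges to the Jacobi equation of $\Cone$.
Let $\sigma_i:=\sup_D|\ell_i|$.
Harnack's inequality and Schauder estimates give $\|\ell_i\|_{C^1(D)}\le C\sigma_i$.
By (\ref{identities}),
$$Q_i(y_i)^{1/2}=\|\psi_i\|_{L^2(D)}\le C(\varepsilon_i+\sigma_i).$$
Comparing with (\ref{eigen}) and (\ref{violation}), we conclude that $\sigma_i/\varepsilon_i\to\infty$.

\emph{Step 3: the limiting Jacobi field.}
Divide the difference of the heights by $\pm\sigma_i$.
A subsequence converges to a positive Jacobi field $h$ on all of $\reg\Cone$, and $\ell_i/\sigma_i$ converges in $C^1(D)$ to $\ell=\pm h/\normal^\flat(\partial_t)$.
Since $a_i/\sigma_i$ and $b_i/\sigma_i$ tend to $0$ in $L^2$, (\ref{identities}) gives
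$$w\cdot\nabla\big(\ell-(w-y_w)\cdot\nabla\ell\big)=0$$
in the sense of distributions.
The vector fields $z$ and $z-y$ are tangent to $\Cone$, and $\normal$ is constant along both.
So the function
$$\chi:=h-(z-y)\cdot\nabla h$$
satisfies $z\cdot\nabla\chi=0$ on an open subset of $\reg\Cone$, hence everywhere by analyticity.

Fix $z\in\reg\Cone$.
By (M3), $h(sz)\to0$ as $s\to\infty$.
The gradient estimate for positive solutions gives $s|\nabla h|(sz)\le C_zh(sz)$.
Thus $\chi(z)=\chi(sz)\to0$, and so $\chi=0$.
This says that $h(y+s(z-y))=sh(z)$ for all $s>0$, which contradicts (M3) for the vertex $y$.
\end{proof}

\subsection{Packing and rectifiability}
We use the numbers $\beta_\mu$ defined in (M5), for $j$-planes.
Let $\mu$ be a finite measure on $\Sigma\cap B_1$.
Suppose that $B(z,t)$ contains a point $x$ which is $(j,\Gamma)$-controlled at scale $2t$, and at which $W(\cdot,2t)$ is at most its $\mu$-average over $B(z,t)$.
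Using the plane through $x$ as a competitor gives
\begin{equation}\label{beta}
\beta_\mu(z,t)^2\le8\Gamma t^{-j}\int_{B(z,t)}W(y,2t)\dif\mu(y).
\end{equation}

\begin{lemma}\label{packing}
Given $j$ and $\Gamma$, there is $\eta>0$ with the following property.
Let $P\subset\Sigma\cap B_1$ be finite, with $\diam P\le r\le1$.
Suppose that each $x\in P$ has a radius $s_x\in(0,r]$ such that:
\begin{enumerate}
\item $B(x,s_x)$ contains no other point of $P$;
\item $\theta(x,r)-\theta(x,s_x)\le\eta$;
\item $x$ is $(j,\Gamma)$-controlled at every scale in $[s_x,\frac18]$.
\end{enumerate}
Then $\sum_{x\in P}s_x^j\le C_2r^j$, where $C_2=C_2(d)$.
\end{lemma}
\begin{proof}
After splitting $P$ into boundedly many pieces, we may assume that $\diam P\le r/100$ and $\#P\ge2$.
If $j=0$, take distinct $x,y\in P$ and use (3) at scale $|x-y|$.
This gives $1\le2\Gamma\eta$, which is false for small $\eta$.

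Let $j\ge1$.
Among the subsets $P'\subseteq P$ with at least two points, choose one which maximizes
$$D:=(\diam P')^{-j}\sum_{x\in P'}s_x^j.$$
It suffices to bound $D$, so assume that $D\ge1$.
Put $\ell:=\diam P'$ and $\mu:=\sum_{x\in P'}s_x^j\delta_x$.
By maximality, $\mu(B(y,t))\le D(2t)^j$ whenever $y\in P'$ and $2t\ge s_y$.

If $\beta_\mu(z,t)\ne0$, then $B(z,t)$ contains two points of $P'$, so $s_y<2t$ for every $y\in P'\cap B(z,t)$.
Then (\ref{beta}) applies, provided that $t\le4\ell$.
By Fubini's theorem and (\ref{dini}),
$$\int\!\!\int_0^{4\ell}\beta_\mu(z,t)^2\frac{\dif t}t\dif\mu(z)
\le8\Gamma\int\!\!\int_{s_y/2}^{4\ell}\frac{\mu(B(y,t))}{t^j}W(y,2t)\frac{\dif t}t\dif\mu(y)
\le C\Gamma D\eta\,\mu(P').$$
By Chebyshev's inequality, the inner integral on the left exceeds $2C\Gamma D\eta$ on at most half of the mass of $\mu$.
Apply (M5), rescaled to a ball of radius $2\ell$ which contains $P'$.
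We obtain $D=\ell^{-j}\mu(P')\le C(1+\Gamma D\eta)$.
If $\eta$ is small, the last term is absorbed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}(2)]
By Proposition \ref{twopoint}(2), $S^j\cap B_1$ is a countable union of sets $X$ of the following kind.
There are $\Gamma$ and $r_0\le1$ such that $\diam X\le r_0$, and each $x\in X$ is $(j,\Gamma)$-controlled at every scale and has $\theta(x,r_0)-\theta(x,0+)\le\eta(j,\Gamma)$.

By Lemma \ref{packing}, for $s\le r$, an $s$-separated subset of $X\cap B(z,r)$ has at most $C(r/s)^j$ points.
If $j=0$, this shows that $X$ is finite.
If $j\ge1$, it shows that the Borel measure $\mu:=\Haus^j(X\cap\cdot)$ satisfies $\mu(B(z,r))\le Cr^j$.
This measure is the restriction of $\Haus^j$ to a Borel set $\tilde X$ with $X\subseteq\tilde X\subseteq\Sigma\cap B_1$.
Every Borel set of positive $\mu$-measure meets $X$, so (\ref{beta}) holds for all $z$ and all $t\le1/16$.
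By Fubini's theorem and (\ref{dini}),
$$\int\!\!\int_0^{1/16}\beta_\mu(z,t)^2\frac{\dif t}t\dif\mu(z)\le C\Gamma\Theta_0\,\mu(\tilde X)<\infty.$$
So $\tilde X$ is $j$-rectifiable by (M6).
\end{proof}

\subsection{The volume estimate}
Proposition \ref{twopoint} gives no information at a point where $W$ is large.
In particular, it does not prevent many hypersurfaces from having singular sets on nearby parallel planes.
This is what Theorem \ref{thmC} rules out.

\begin{lemma}\label{dichotomy}
Given $\eta,\tau\in(0,1)$, there is $\delta\in(0,\tau]$ with the following property.
Let $0<s\le1$, $\Theta\in\RR$, and $x\in Z_{\delta s}$, and suppose that $\theta(x,\tau s)<\Theta-\eta$.
Then the set
$$X:=\{y\in Z_{\delta s}\cap B_1\cap B(x,s):\ \Theta-\delta\le\theta(y,\tau s)\le\theta(y,s)\le\Theta\}$$
lies within distance $\tau s$ of an affine $(m-1)$-plane. If $m=0$, this means that $X$ is empty.
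\end{lemma}
\begin{proof}
Take counterexamples with $\delta_i\to0$.
Choose $y_i^0,\dots,y_i^m\in X_i$, each at distance at least $\tau s_i$ from the affine span of its predecessors.
Blow up at $(x_i,s_i)$.
The limits $y^0,\dots,y^m$ are affinely independent.
By Lemma \ref{pinched}, the limit of $E_{y_i^a}$ is a cone with vertex $y^a$.
It is singular at $y^a$, since $s_i\kappa(y_i^a)\ge1/\delta_i$.
By Lemma \ref{nested}, all of these cones are the same set $E$.
In suitable coordinates $E=\Omega\times\RR^m$, where $\Omega\subset\RR^8$ is a nonflat cone, so the singular set of $E$ is the affine span of $y^0,\dots,y^m$.

The limit $E'$ of $E_{x_i}$ is nested with $E$, and is singular at the limit of $x_i$.
Theorem \ref{thmC}, applied to $\Omega$ or to its complement, shows that $E'=E$.
So the limit of $x_i$ is also a vertex of $E$.
Therefore $\theta(x_i,\tau s_i)-\theta(y_i^0,\tau s_i)\to0$.
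But this difference is less than $\delta_i-\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}(1)]
Let $P$ be a maximal $\rho$-separated subset of $Z_\rho\cap B_1$.
We must show that $\#P\le C\rho^{-m}$.
Let $\mathcal N(\Theta)$ be the least constant such that
$$\#P'\le\mathcal N(\Theta)(r/\rho)^m$$
whenever $\rho\le r\le1$, $P'\subseteq P$, $\diam P'\le r$, and $\theta(\cdot,r)\le\Theta$ on $P'$.
It is finite because $P$ is finite, and it vanishes for $\Theta\le0$.
It suffices to bound $\mathcal N(\Theta_0)$ in terms of $d$.

Let $\Gamma$ be given by Proposition \ref{twopoint}(1), and $\eta=\eta(m,\Gamma)$ by Lemma \ref{packing}.
Let $\tau\in(0,1)$ be chosen below, and let $\delta=\delta(\eta,\tau)$ be given by Lemma \ref{dichotomy}.
Fix $P'$ and $r$ as above.
For $x\in P'$, let $s_x$ be the first of the numbers $s=r,\tau r,\tau^2r,\dots$ such that
$$\delta s<\rho\qquad\text{or}\qquad\theta(x,\tau s)<\Theta-\eta.$$
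Either $s_x=r$, or both conditions fail for $s=s_x/\tau$.
In each case $s_x\ge\rho$ and $\theta(x,r)-\theta(x,s_x)\le\eta$.

Go through $P'$ in order of decreasing $s_x$, and keep a point unless it lies in the ball $B(y,s_y)$ of a point $y$ already kept.
The resulting set $P''$ satisfies the hypotheses of Lemma \ref{packing}, because $Z_\rho\subseteq Z_t$ for $t\ge\rho$.
Thus
\begin{equation}\label{cover}
P'\subseteq\bigcup_{x\in P''}B(x,s_x),\qquad\sum_{x\in P''}s_x^m\le C_2r^m.
\end{equation}

Let $x\in P''$ and $s:=s_x$.
If $\delta s<\rho$, then $B(x,s)$ contains at most $C\delta^{-d}\le C\delta^{-d}(s/\rho)^m$ points of $P$.
Otherwise $P\subseteq Z_{\delta s}$ and $\tau s\ge\rho$, and Lemma \ref{dichotomy} applies.
It shows that the points $y\in P'\cap B(x,s)$ with $\theta(y,\tau s)\ge\Theta-\delta$ can be split into at most $C\tau^{1-m}$ sets of diameter at most $\tau s$.
The other points of $P'\cap B(x,s)$ can be split into at most $C\tau^{-d}$ such sets.
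In every case,
$$\#(P'\cap B(x,s))\le C\big(\tau\mathcal N(\Theta)+\tau^{m-d}\mathcal N(\Theta-\delta)+\delta^{-d}\big)(s/\rho)^m.$$
Summing with (\ref{cover}), we get
$$\mathcal N(\Theta)\le C_3\big(\tau\mathcal N(\Theta)+\tau^{m-d}\mathcal N(\Theta-\delta)+\delta^{-d}\big),$$
where $C_3\ge1$ depends only on $d$.
Choose $\tau:=1/(2C_3)$ and absorb the first term.
Iterating $\lceil\Theta_0/\delta\rceil$ times bounds $\mathcal N(\Theta_0)$.
\end{proof}

\section{Application to \texorpdfstring{$1$}{1}-harmonic functions}\label{application}
\subsection{Proof of Theorem \ref{thmA}: from functions to laminations}
Assertions (1a)--(1c) are local, so let $u$ have least gradient in $(B_4,g)$.
The sets $\{u>t\}$ and $\{u\ge t\}$, $t\in[-\infty,\infty]$, are minimizers \cite[Theorem 1]{BDG}; this also gives (1d).
They form a chain $\Fam$, which is closed because every sequence in it has a monotone subsequence.
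Since $\partial\{u\ge t\}=\partial\{u<t\}$, we have $\Sigma=\Sigma_u$ and $S_u=\{\kappa=\infty\}$.
So $S_u$ is closed, and the rest of (1a) follows from (M1) and Theorem \ref{thmB}.

If $p\in B_{1/2}$ and $r_u(p)<\rho\le1/2$, then $B(p,\rho)$ meets $Z_\rho\cap B_1$.
So Theorem \ref{thmB} also gives the two inequalities in Corollary \ref{cor}.

\subsubsection{Flow boxes}
Let $p\in B_{1/2}\cap\Sigma\setminus S_u$.
Since $\kappa$ is upper semicontinuous, $r_u(p)>0$; put $r:=r_u(p)/2$.
For each $\varepsilon>0$ there is $c=c(\varepsilon,d)>0$ such that
\begin{equation}\label{parallel}
|\normal(x)-\normal(p)|\le\varepsilon\qquad\text{for }x\in\Sigma\cap B(p,cr).
\end{equation}
Indeed, take counterexamples with $c_i\to0$, and blow up at $(p_i,\sqrt{c_i}\,r_i)$.
The limits of $E_{p_i}$ and $E_{x_i}$ are nested half-spaces whose boundaries contain $0$.
They are therefore equal, and smooth convergence gives a contradiction.

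Choose linear coordinates $(w,t)$ at $p$ with $\normal(p)^\flat$ a positive multiple of $\dif t$, and rescale by a factor comparable to $r$.
By (\ref{parallel}) with $\varepsilon$ small, each $1_E$, $E\in\Fam$, is nondecreasing in $t$ on $\{|w|<2,\ |t|<2\}$.
If $\partial E$ meets $\{|w|<2,\ |t|\le1\}$, then $E$ is the epigraph of a function on $\{|w|<2\}$ with gradient at most $1/100$.

We now use the construction of \cite{Sol}, \cite[Appendix B]{CM}, and \cite[\S2]{Bac}.
Let $K$ be the compact set of $k\in[-1,1]$ with $(0,k)\in\Sigma$, and let $f_k$ be the function whose graph passes through $(0,k)$.
For $k<l$ in $K$, the difference $f_l-f_k$ is a positive solution of a uniformly elliptic linear equation with uniformly smooth coefficients.
Hence on $\{|w|\le1\}$,
\begin{equation}\label{harnack}
C^{-1}(l-k)\le f_l-f_k\le C(l-k),\qquad|\nabla f_l-\nabla f_k|\le C(l-k).
\end{equation}
Extend $k\mapsto f_k$ linearly across the gaps of $K$, and by vertical translation beyond its endpoints.
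This preserves (\ref{harnack}) and the gradient bound.
So $F(k,w):=(w,f_k(w))$, for $|k|<1/2$ and $|w|<1$, is a bi-Lipschitz flow box for $\Sigma$, in which $\normal$ is Lipschitz.
Each level set meets this flow box in one plaque or not at all.
This proves (1b), and undoing the rescaling completes the proof of Corollary \ref{cor}.

\subsubsection{The transverse measure}
The normal $\normal$ points towards increasing $k$, so it is an orientation.
In a flow box, let $k(t)$ be the label of $\partial\{u>t\}$, for those $t$ such that this level set meets the box.
Let $\mu$ be the image of Lebesgue measure under $t\mapsto k(t)$.
The measure of a set of plaques is the length of the corresponding set of values $t$, so transition maps preserve $\mu$.
By the coarea formula, $\mu$ is locally finite and
$$\dif u=\int_\RR\dif1_{\{u>t\}}\dif t=\int_K\normal^\flat\,\Haus^{d-1}|_{N_k}\dif\mu(k).$$
No level set meets an open set on which $u$ is constant, so $\mu$ has full support.
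This proves (1c).

\subsection{Proof of Theorem \ref{thmA}: from laminations to functions}
Outside the support of the lamination, $u$ is locally constant.
So let $F:I\times J\to M$ be an oriented flow box, with $I,J$ open, and let $p\in N_{k_0}$.
Write $E_k:=F(\{k'>k\}\times J)$.
The plaques are smooth by elliptic regularity.

\begin{lemma}\label{automatic}
If $k_i\to k$ in $K$, then $N_{k_i}\to N_k$ locally smoothly, with multiplicity one.
\end{lemma}
\begin{proof}
Since $F$ is bi-Lipschitz, the plaques have uniformly bounded area ratios, and $N_{k_i}\to N_k$ locally in Hausdorff distance.
By the compactness and constancy theorems for integral varifolds \cite{All}, a subsequence converges to $N_k$ with some integer multiplicity $Q\ge1$.
By Allard's regularity theorem \cite{All}, it suffices to rule out $Q\ge2$.

Suppose that $Q\ge2$.
Dilate normal coordinates at a point of $N_k$ by factors which tend to infinity slowly.
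We obtain hypersurfaces $N_i'$, minimal for metrics converging to the euclidean metric, which converge to the horizontal hyperplane with multiplicity $Q$.
Let $e_i$ be the squared distance from the tangent plane of $N_i'$ to the horizontal.
Then $\int_{N_i'\cap B_2}e_i\to0$.
By the Vitali covering lemma and the area bound, there are $q_i\in N_i'\cap B_{1/2}$ with
\begin{equation}\label{maximal}
\sup_{0<s\le1}s^{1-d}\int_{N_i'\cap B(q_i,s)}e_i\to0.
\end{equation}
The area of $N_i'\cap B(q_i,s)$, divided by that of a flat disk of radius $s$, is continuous in $s$.
This ratio tends to $1$ as $s\to0$, and for fixed $s$ it tends to $Q$ as $i\to\infty$.
So it equals $3/2$ at some $s_i\to0$.

Blow up at $(q_i,s_i)$.
A subsequence converges to a stationary integral varifold $V$ in $\RR^d$, whose tangent planes are horizontal by (\ref{maximal}).
Stationarity then makes $V$ invariant under horizontal translations, so $V$ is a sum of horizontal hyperplanes with integer multiplicities.
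By the monotonicity formula, $\supp V$ is the local Hausdorff limit of the rescaled plaques.
By the Arzel\`a--Ascoli theorem, applied to the rescaled maps $F(k_i,\cdot)$, this limit is a bi-Lipschitz image of $\RR^{d-1}$, and in particular is connected.
So $V$ is an integer multiple of one hyperplane through $0$, and its area ratio cannot be $3/2$.
\end{proof}

By Lemma \ref{automatic}, there are coordinates $(w,t)$ centered at $p$ in which the plaques $N_k$, for $k\in K$ near $k_0$, are graphs of functions $f_k$ which are bounded in $C^3$.
Since $E_k\to E_{k_0}$ in $L^1$ as $k\to k_0$, we may assume that each $E_k$ is the epigraph of $f_k$.
We show that these sets are minimizers in a common neighborhood of $p$, by a subcalibration argument as in \cite{DP}.

Let $\mathcal M(f)$ be the tangential divergence of the upward unit normal along the graph of $f$.
Its linearization at $f_k$ is $-(a^{ij}\partial_{ij}+b^i\partial_i+c)$, where the coefficients are bounded and elliptic uniformly in $k$.
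Let $\varphi:=1-A|w|^2$.
If $A$ is large, then on $\{|w|\le1/A\}$,
$$\varphi\ge\tfrac12,\qquad a^{ij}\partial_{ij}\varphi+b^i\partial_i\varphi+c\varphi\le-1.$$
So there is $s_0>0$, independent of $k$, such that $\mathcal M(f_k+s\varphi)$ has the sign of $s$ for $|s|\le s_0$.
The graphs of $f_k+s\varphi$ foliate a region which, for $k$ near $k_0$, contains a fixed ball $U\ni p$.
Their upward unit normal $X$ has $\Div X\ge0$ on $E_k$, and $\Div X\le0$ outside $E_k$.
Hence, if $E\mathbin\triangle E_k\Subset U$,
$$\int_U|\dif1_E|\ge\int_UX\cdot\dif1_E=\int_U|\dif1_{E_k}|-\int_U(1_E-1_{E_k})\Div X\ge\int_U|\dif1_{E_k}|.$$
After shrinking $U$, we conclude that $E_k$ is a minimizer in $U$ for every $k\in K$.

Finally, $\dif u=\int_K\dif1_{E_k}\dif\mu(k)$ in the flow box.
So $u\circ F$ is a nondecreasing function of $k$ alone, which is constant on the gaps of $K$.
Each superlevel set of $u$ therefore agrees in $U$ with $\emptyset$, with $U$, or with some $E_k$, $k\in K$.
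By the coarea formula, $u$ has least gradient in $U$.
Its level sets there are plaques, so $S_u=\emptyset$.
This completes the proof of Theorem \ref{thmA}. \qed

\appendix
\section{Geometric measure theory}\label{gmt}
\subsection{Minimizers}
\begin{enumerate}
\item[(M1)] \cite[Chapter 7]{Sim83}
Boundaries of minimizers have interior area ratios bounded above and below, uniformly for metrics close to a fixed one.
If $g_i\to g$ in $C^4_\loc$, then a sequence of $g_i$-minimizers has a subsequence converging in $L^1_\loc$ to a $g$-minimizer.
The boundaries converge as measures and locally in Hausdorff distance.
Near regular points of the limit they converge in $C^3$ as single graphs.
A boundary point is regular if a tangent cone there has its boundary in a half-space.
The translations which preserve a nonflat cone in $\RR^d$ form a space of dimension at most $d-8$.
In particular, there are no singular points if $d\le7$.

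\item[(M2)] The regular part of the boundary of an entire minimizer is real analytic, unbounded, and connected \cite{BG}.
Two nested entire minimizers whose boundaries meet are equal \cite{Sim87}.

\item[(M3)] \cite[Lemma 4.3]{CMS24}, after work of Simon and of Wang \cite{Wan}.
Let $\Cone$ be the boundary of a nonflat cone with vertex $0$.
If $h>0$ solves $\Delta h+|\Two|^2h=0$ on $\reg\Cone$, then $h(sz)\to0$ as $s\to\infty$ for each $z\in\reg\Cone$.

\item[(M4)] Let $\Omega\subset\RR^8$ be a nonflat cone, taken to be open, with vertex $0$.
There is a smooth, connected, properly embedded minimizing hypersurface $H\subset\Omega$, with $\dist(0,H)=1$, which meets each ray of $\Omega$ exactly once and transversally.
Its dilates $tH$ converge to $\partial\Omega$ as $t\to0$, smoothly away from $0$ \cite[Theorem 2.1]{HS}.
The first eigenvalue of $-\Delta-|\Two|^2$ on the link of $\partial\Omega$ is at least $-25/4$ by stability, and is at most $-6$ \cite[\S6.1]{Sms}.
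\end{enumerate}

\subsection{Reifenberg theorems}
For $j\ge1$ and a measure $\mu$ on $\RR^d$, let
$$\beta_\mu(z,t)^2:=\inf_L\,t^{-j-2}\int_{B(z,t)}\dist(y,L)^2\dif\mu(y),$$
where $L$ ranges over affine $j$-planes.
\begin{enumerate}
\item[(M5)] \cite[\S2.2]{ENV}, refining the discrete Reifenberg theorem of Naber and Valtorta.
Let $\mu=\sum_{x\in P}s_x^j\delta_x$, where $P\subset B_1$ is finite, $0<s_x\le1$, and $B(x,s_x)\cap P=\{x\}$.
Then for every $A>0$,
$$\mu(B_1)\le C(d)(1+A)+\mu\Big\{z:\int_0^2\beta_\mu(z,t)^2\frac{\dif t}t>A\Big\}.$$

\item[(M6)] \cite{AT}
Let $X\subset\RR^d$ be Borel with $\Haus^j(X)<\infty$, and let $\mu:=\Haus^j|_X$.
If $\int_0^1\beta_\mu(z,t)^2\dif t/t<\infty$ for $\mu$-almost every $z$, then $X$ is countably $j$-rectifiable.
\end{enumerate}

\end{document}
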